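\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Efimov effects from zero energy eigenvalues]{Efimov effects generated by zero energy eigenvalues for four particles in dimension two}
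\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider four particles in the plane with arbitrary masses and short-range two- and three-body potentials, assuming that the essential spectrum is $[0,\infty)$. We give a necessary and sufficient condition for the existence of infinitely many bound states, and find the asymptotics of the number $N(E)$ of eigenvalues below $-E$ whenever it holds. Two of the three possible laws are caused by square integrable three-body states at zero energy. In one, $N(E)$ grows like $|\log E|^{1/4}$. In the other it grows like $\log|\log E|$, although every three-body virtual level is an eigenvalue. Both occur for smooth, compactly supported pair potentials.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the negative eigenvalues of the operator
\begin{equation}\label{H}
H=-\Delta+\sum_a V_a(x^a)+\sum_T V_T(x^T),
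\end{equation}
which describes four particles in the plane with the center of mass removed. The masses are $m_1,\dots,m_4>0$, and $H$ acts on $L^2(X)$, where $X=\{x\in(\R^2)^4:\sum m_ix_i=0\}$ has the norm $|x|^2=2\sum m_i|x_i|^2$. The index $a$ runs over the six pairs and $T$ over the four triples. If $C$ is a pair or a triple, $X_C$ is the subspace on which the particles of $C$ coincide, and $x^C$ is the orthogonal projection of $x$ onto $X^C=X_C^\perp$. Thus $X\cong\R^6$, $X^T\cong\R^4$ and $X^a\cong\R^2$. The potentials are real and measurable, any of them may vanish, and
\begin{equation}\label{decay}
|V_C(y)|\les\la y\ra^{-2-2\delta}\qquad\text{for some }0<\delta\le\tfrac12 .
\end{equation}
The subsystems are described by $H_a=-\Delta+V_a$ on $L^2(X^a)$ and $H_T=-\Delta+\sum_{a\subset T}V_a+V_T$ on $L^2(X^T)$. We assume that
\begin{equation}\label{pos}
H_a\ge0\quad\text{and}\quad H_T\ge0\qquad\text{for all }a,T.
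\end{equation}
By the HVZ theorem this means that the essential spectrum of $H$ is $[0,\infty)$. Let $N(E)$ be the number of eigenvalues of $H$ below $-E$. One speaks of an Efimov effect if $N(E)$ is unbounded as $E\to0^+$.

Efimov \cite{Ef} discovered the effect for three particles in $\R^3$. It was proved by Yafaev \cite{Ya}, see also \cite{OS}, and Sobolev \cite{Sob} showed that $N(E)\sim c|\log E|$ with $c$ independent of the shape of the potentials. Three resonant fermions in the plane obey a $\log|\log E|$ law \cite{NMS,Grid2}. In these examples the virtual levels of the subsystems are resonances, that is, the zero energy solutions are not square integrable. In the other direction, many proofs of finiteness follow a principle that goes back to Vugalter and Zhislin \cite{VZ}: virtual levels that are eigenvalues do not produce the effect. This is how Gridnev \cite{Grid1} treated four bosons in $\R^3$, and how Barth, Bitter and Vugalter \cite{BBV} treated five or more particles in the plane.

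Four planar particles are the case left open in \cite{BBV}. Nishida \cite{Ni} predicted an Efimov effect for four bosons with no pair forces and a resonant three-body force. Rau and Schulz \cite{RS} recently proved that there can be infinitely many bound states when there are only three-body forces and each triple has a virtual level. A formal argument in \cite{Univ} indicates that pair forces cut off Nishida's sequence. We determine what happens for all masses and all potentials satisfying \eqref{decay} and \eqref{pos}.

Call a pair $a$ \emph{resonant} if $H_a\phi=0$ has a nonzero bounded solution, and \emph{regular} otherwise. Under \eqref{pos} this is the distinction between an s-wave resonance and a regular threshold in \cite{JN,Gr}. A pair with $V_a=0$ is resonant. Let $k_T\in\{0,1,2,3\}$ be the number of regular pairs in $T$. A nonnegative Schr\"odinger operator is \emph{subcritical} if it dominates a positive multiple of the indicator function of a ball, and \emph{critical} otherwise. We say that $T$ has a virtual level if $H_T$ is critical, and put
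\[
\cC=\{T: H_T\text{ is critical}\},\qquad \cC_k=\{T\in\cC:k_T=k\}.
\]
For $T\in\cC$ the equation $H_T\psi_T=0$ has a positive solution, unique up to a factor. We show in Section~\ref{sec:three} that it can be normalized so that
\begin{equation}\label{psiasym}
\psi_T(z)\sim|z|^{-2}(\log|z|)^{-k_T}
\end{equation}
along every ray on which no two particles coincide, and that $\psi_T\in L^2$ exactly when $k_T\ge1$. In that case let $n_T=\|\psi_T\|_2^2/(2\pi^2)$. Finally, let $M=\sum m_i$, and for the triples $T\ne T'$ that omit the particles $i$ and $j$ let
\begin{equation}\label{G}
G_{TT'}=\frac{(M-m_i)(M-m_j)}{M(M-m_i-m_j)},\qquad G_{TT}=0.
\end{equation}
We write $B_+$ for the positive part of a symmetric matrix $B$. The main result is the following classification.

\begin{theorem}\label{thm:main}
Assume \eqref{decay} and \eqref{pos}, and let $E\to0^+$.
\begin{enumerate}
\item[(i)] If $\cC_0$ has at least two elements and $G^0=(G_{TT'})_{T,T'\in\cC_0}$, then
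\[
N(E)\sim\frac2\pi\,\tr\big[(G^0)_+^{1/2}\big]\,|\log E|^{1/2}.
\]
\item[(ii)] If $\cC_0=\{T_0\}$ and $\cC_1\neq\emptyset$, then
\[
N(E)\sim\frac4\pi\Big(2\sum_{T\in\cC_1}\frac{G_{T_0T}^2}{n_T}\Big)^{1/4}|\log E|^{1/4}.
\]
\item[(iii)] If $\cC_0=\emptyset$ and $\cM=\big(2G_{TT'}/\sqrt{n_Tn_{T'}}\big)_{T,T'\in\cC_1}$, then
\[
N(E)=\frac1\pi\,\tr\big[(\cM-\tfrac14)_+^{1/2}\big]\log|\log E|+O(1).
\]
The trace is zero if $\cC_1$ is empty.
\item[(iv)] If $\cC_0$ has one element and $\cC_1=\emptyset$, then $N(E)=O(1)$.
\end{enumerate}
In particular, $H$ has infinitely many negative eigenvalues if and only if we are in case \textup{(i)}, in case \textup{(ii)}, or in case \textup{(iii)} with an eigenvalue of $\cM$ larger than $\frac14$.
\end{theorem}

Our main interest is in the criterion itself and in cases (ii) and (iii), for which we know of no earlier prediction. In (ii) the $n$th eigenvalue is $-\exp(-(c+o(1))n^4)$, and the effect comes from the coupling of a resonance to an eigenvalue. In (iii) all three-body virtual levels are eigenvalues, so the principle described above fails for four planar particles. In both cases the constant depends on the potentials, and in (iii) so does the existence of the effect; see Remark~\ref{rmk:n}. As a check on the constants, for equal masses with all four triples in $\cC_0$ the only positive eigenvalue of $G^0$ is $27/8$. Then (i) gives the exponent $2\pi^2n^2/27$ predicted in \cite{Ni}.

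The two new laws do not require three-body forces.

\begin{theorem}\label{thm:ex}
In each of the following cases there are radial pair potentials $V_a\in C_c^\infty$ such that \eqref{pos} and the stated conclusion hold with all $V_T=0$.
\begin{enumerate}
\item[(a)] The masses are equal. Then $N(E)\sim c|\log E|^{1/4}$ with $c>0$.
\item[(b)] The masses are $1,1,m,m$ with $m$ sufficiently large. Then $\psi_T\in L^2$ for every $T\in\cC$, and $N(E)=c\log|\log E|+O(1)$ with $c>0$.
\end{enumerate}
\end{theorem}

The idea behind these results has a parallel in dispersive estimates in dimension two. Green \cite{Gr} showed for the wave equation that a regular threshold improves the free local decay $t^{-1}$ to the integrable rate $t^{-1}(\log t)^{-2}$, while an s-wave resonance leaves the free dispersive rate intact. See \cite{Mur1,Kop,EG} for earlier results on this gain. The same dichotomy appears here in space. Without pair forces, the mass of a three-body virtual level is distributed in $\rho=|z|$ like $\rho^{-1}d\rho$, which just fails to be integrable. Each regular pair multiplies this density by $(\log\rho)^{-2}$, and a resonant pair leaves it unchanged. With $s=\log|x|$, the normalized amplitude of a critical triple at distance $|x|$ is therefore of size $s^{-1/2}$ if $k_T=0$ and $s^{-k_T}$ otherwise. Two triples are coupled by the product of their amplitudes, and this product competes with the Hardy term $1/(4s^2)$. The products $s^{-1}$, $s^{-3/2}$ and $s^{-2}$ give the three laws.

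In place of resolvent expansions we use positive solutions and quadratic forms. Products of two-body solutions go back to Jastrow \cite{Ja}, and variational proofs of the Efimov effect to \cite{OS}. Logarithmic corrections for three planar bosons appear at a formal level in the physics literature, see \cite{NFJG,LYT}.

Sections~\ref{sec:two} and \ref{sec:three} describe the zero energy solutions for two and three particles. In Section~\ref{sec:red} we bound $H$ from above and below by systems of ordinary differential operators. Their eigenvalues are counted in Section~\ref{sec:count}, which proves Theorem~\ref{thm:main}. Theorem~\ref{thm:ex} is proved in Section~\ref{sec:ex}.

Throughout, functions are real, $f\approx g$ means $f\les g\les f$, and $\chi$ is a smooth function with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{Two Particles}\label{sec:two}

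We first recall some facts about an operator $L=-\Delta+W\ge0$ on $\R^n$ with $W$ bounded, see \cite{Mur2,Pin}. If $L$ is subcritical, then for every ball $B$ there is $\kappa>0$ with $L\ge\kappa\one_B$. For the largest such $\kappa$, the operator $L-\kappa\one_B$ is critical. If $L$ is critical, then $L\psi=0$ has a positive solution, unique up to a factor and called the ground state. It has minimal growth: if $v$ is a positive supersolution on $\{|z|\ge r\}$ and $\psi\le v$ on $\{|z|=r\}$, then $\psi\le v$ on $\{|z|\ge r\}$.

We also use the following comparison principle.

\begin{lemma}\label{lem:comp}
Let $n=2$ or $4$, and let $W$ be bounded. On $\{|z|\ge r\}\subset\R^n$ let $v_1$ be a subsolution and $v_2$ a positive supersolution of $-\Delta+W$. If $v_1\les|z|^{2-n}$, and $v_1\le v_2$ on $\{|z|=r\}$, then $v_1\le v_2$.
\end{lemma}

\begin{proof}
The function $g=(v_1-v_2)_+$ is a subsolution that vanishes on the boundary. For a compactly supported cut-off $\eta$,
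\[
\int v_2^2|\nabla(\eta g/v_2)|^2\le\int|\nabla(\eta g)|^2+W(\eta g)^2\le\int g^2|\nabla\eta|^2 .
\]
The right side tends to zero along a sequence $\eta\to1$, which we take to be logarithmic cut-offs if $n=2$. So $g/v_2$ is constant, and hence zero.
\end{proof}

The first part of the next lemma is a known form of the threshold dichotomy in the plane, compare \cite{JN,Mur2}. We include a proof.

\begin{lemma}\label{lem:two}
If $H_a\ge0$, then $H_a\phi_a=0$ has a positive $C^1$ solution such that, for $|y|\ge1$,
\begin{align*}
\phi_a&=1+O(|y|^{-\delta}),&\nabla\phi_a&=O(|y|^{-1-\delta})&&\text{if $a$ is resonant},\\
\phi_a&=\log|y|+c+O(|y|^{-\delta}),&\nabla\phi_a&=\frac{y}{|y|^2}+O(|y|^{-1-\delta})&&\text{if $a$ is regular}.
\end{align*}
If $a$ is resonant then $H_a$ is critical. With $B_a=\nabla\log\phi_a$, there is a smooth function $\zeta_a$ with
\begin{equation}\label{zeta}
|\zeta_a|\les\la y\ra^{1/2},\qquad|\nabla\zeta_a|\les\la y\ra^{-1/2},\qquad(\Delta+2B_a\cdot\nabla)\zeta_a\ge\la y\ra^{-3/2}.
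\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the Banach space of continuous functions that are $O(\la y\ra^{\delta/2})$, and let $K\phi=-\frac1{2\pi}\log|\cdot|*(V_a\phi)$. For $\phi\in Y$ and $\beta=\frac1{2\pi}\int V_a\phi$, the bound \eqref{decay} gives
\[
-K\phi=\beta\log|y|+O(|y|^{-\delta}),\qquad-\nabla K\phi=\beta y|y|^{-2}+O(|y|^{-1-\delta}).
\]
Since $\nabla K\phi$ is bounded, $K$ is compact on $Y$. The map $(\phi,c)\mapsto\phi+K\phi-c$ from $Y\oplus\R$ to $Y$ therefore has index one, and $\phi+K\phi=c$ has a solution $\phi\ne0$. It solves $H_a\phi=0$. If $a$ is regular then $\beta\neq0$, and we normalize $\beta=1$. If $a$ is resonant we take for $\phi$ a bounded solution instead. Then $\phi+K\phi$ is constant by Liouville's theorem, and $\beta=0$.

In both cases the negative part $\phi_-$ is bounded. For logarithmic cut-offs $\eta$, the quadratic form of $H_a$ at $\eta\phi_-$ equals $\int\phi_-^2|\nabla\eta|^2$, which tends to zero. As $H_a\ge0$, the Cauchy--Schwarz inequality shows that $\phi_-$ is a solution. By Harnack's inequality $\phi$ has a strict sign, and we may take $\phi>0$. In the resonant case the same computation for $\eta\phi$ shows that $H_a$ is critical. Also $c>0$ in that case, by Lemma~\ref{lem:comp}, because $1+|y|^{-\delta}$ is a subsolution for large $|y|$.

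For \eqref{zeta}, write $\mathcal D=\Delta+2B_a\cdot\nabla$ and $\zeta=\la y\ra^{1/2}$. Since $B_a=o(|y|^{-1})$, there is $t_0$ with $\mathcal D\zeta\ge\frac18\la y\ra^{-3/2}$ where $\zeta\ge t_0$. Let $\Gamma$ be smooth and convex, zero on $(-\infty,t_0]$, and of slope one on $[t_0+1,\infty)$. Then $\mathcal D\Gamma(\zeta)\ge\Gamma'(\zeta)\mathcal D\zeta\ge0$. Let $\zeta_0\in C_c^\infty$ equal $e^{\nu y_1}$ on $\{\zeta\le t_0+1\}$, with $\nu>2\|B_a\|_\infty$, so that $\mathcal D\zeta_0\gtrsim1$ there. For large $C$, a multiple of $\zeta_0+C\Gamma(\zeta)$ satisfies \eqref{zeta}.
\end{proof}

\section{Three Particles}\label{sec:three}

Fix a triple $T$ whose pairs satisfy $H_a\ge0$. For $z\in X^T$ write $\rho=|z|$ and $\sigma=\log\rho$. Let $k=k_T$, and let $\mu=2$ if $k=0$ and $\mu=1$ otherwise. Put
\[
\Phi=\prod_{a\subset T}\phi_a(z^a),\qquad F=\Phi\,\rho^{-2}\sigma^{-2k},\qquad d=\min_{a\subset T}\la z^a\ra .
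\]
The aim of this section is the following precise form of \eqref{psiasym}.

\begin{prop}\label{prop:three}
If $H_T$ is critical, its ground state $\psi$ can be normalized so that
\begin{equation}\label{psi}
\psi=F(1+\mathfrak r),\qquad|\mathfrak r|+d|\nabla\mathfrak r|\les\sigma^{-\mu}\qquad\text{for large }\rho.
\end{equation}
Moreover $\psi\approx\Phi\la z\ra^{-2}\log^{-2k}(e+\rho)$ on $X^T$, and as $r\to\infty$,
\begin{equation}\label{mass}
\frac1{2\pi^2}\int_{\rho<r}\psi^2\,dz=\begin{cases}\log r+O(1),&k=0,\\ n_T+O(1/\log r),&k\ge1.\end{cases}
\end{equation}
\end{prop}

We begin with barriers, for which no assumption on the sign of $H_T$ is needed. Let $\tau_a=\rho/\la z^a\ra$ and $\Sigma=\sum_{a\subset T}\tau_a^{3/2}$. For large $\rho$ we have $\tau_a\gtrsim1$. Since $|z^a|+|z^b|\approx\rho$ for $a\ne b$, we also have $\min(\tau_a,\tau_b)\les1$.

\begin{lemma}\label{lem:bar}
There are $r_0$ and positive functions $F_\pm=F(1+O(\sigma^{-\mu}))$ such that, for $\rho\ge r_0$,
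\[
\pm H_TF_\pm\ge0,\qquad|H_TF|\les\rho^{-2}\sigma^{-\mu-1}\Sigma F.
\]
Furthermore $H_T+\Lambda\one_{\{\rho<L\}}\ge0$ for some $\Lambda,L>0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{conj}
\cL:=\Phi^{-1}H_T\Phi=-\Delta-2\sum_aB_a\cdot\nabla+W,\qquad W=V_T-\sum_{a\ne b}B_a\cdot B_b .
\end{equation}
For a regular pair, $|\phi_a-\sigma|+\sigma/\phi_a\les1+|\log\tau_a|$. For any pair, $\la z^a\ra^{-\delta}=\rho^{-\delta}\tau_a^\delta$. Lemma~\ref{lem:two} therefore gives
\[
|B_a|\les\rho^{-1}\sigma^{-\mu}\tau_a^{3/2},\qquad\sum_az\cdot B_a=\frac k\sigma+O(\sigma^{-\mu-1}\Sigma),\qquad|W|\les\rho^{-2}\sigma^{-\mu-1}\Sigma .
\]
The function $h_\nu=\rho^{-2}\sigma^{-\nu}$ satisfies
\[
\nabla h_\nu=-\Big(2+\frac\nu\sigma\Big)\frac{z}{\rho^2}h_\nu,\qquad\Delta h_\nu=\rho^{-2}h_\nu\Big(\frac{2\nu}\sigma+\frac{\nu(\nu+1)}{\sigma^2}\Big).
\]
Hence
\begin{equation}\label{Lh}
\cL h_\nu=\rho^{-2}h_\nu\Big[\frac{4k-2\nu}\sigma+O(\nu\sigma^{-2})+O(\sigma^{-\mu-1}\Sigma)\Big].
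\end{equation}
The leading term cancels for $\nu=2k$. With $g=\rho^{-2}h_{2k+\mu+1}$ we obtain
\[
|\cL h_{2k}|\les g\Sigma,\qquad\cL h_{2k+\mu}=g\,[-2\mu+O(\Sigma/\sigma)].
\]
The first of these is the bound for $H_TF$.

To absorb the singular factor $\Sigma$, let $h=\rho^{-1/2}h_{2k+\mu+1}$ and $Y=h\sum_a\zeta_a(z^a)$. Then $|Y|\les h_{2k+\mu+1}$, and
\[
\cL(h\zeta_a)=-h(\Delta+2B_a\cdot\nabla)\zeta_a-2h\sum_{b\ne a}B_b\cdot\nabla\zeta_a-2\nabla h\cdot\nabla\zeta_a+\zeta_a\cL h .
\]
By \eqref{zeta} the first term is at most $-g\tau_a^{3/2}$. The others are $O(g\Sigma/\sigma)$, $O(g\tau_a^{1/2})$ and $O(g+g\Sigma/\sigma)$, respectively. So $\cL Y\le g(C_1-\frac12\Sigma)$ for large $\rho$. It follows that $Y_1=Y+C_1h_{2k+\mu}$ satisfies $\cL Y_1\le-\frac14g\Sigma$ for large $\rho$. We take $F_\pm=\Phi(h_{2k}\mp C_2Y_1)$ with $C_2$ large.

Finally, extend $F_+/\Phi$ from a neighborhood of infinity to a smooth positive function on $X^T$. Its product with $\Phi$ is a positive supersolution of $H_T+\Lambda\one_{\{\rho<L\}}$ for suitable $\Lambda,L$, so this operator is nonnegative.
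\end{proof}

Every power of $\log(e+|y|)$ is a Muckenhoupt $A_2$ weight. By H\"older's inequality, $\Phi^2$ is an $A_2$ weight on $\R^4$. We use two theorems of Fabes, Kenig and Serapioni \cite{FKS} on such a weight $w$. The Poincar\'e inequality holds on balls for the measure $w\,dz$, and Harnack's inequality holds for nonnegative solutions of $\dv(w\nabla g)=0$. The constants are scale invariant and depend only on the $A_2$ constant.

\begin{proof}[Proof of Proposition~\ref{prop:three}]
By the usual Harnack inequality, $\psi\approx\psi(0)$ for $\rho\le r_0$. Minimal growth gives $\psi\les\psi(0)F_+$ for $\rho\ge r_0$, and Lemma~\ref{lem:comp} gives $\psi\gtrsim\psi(0)F_-$. In particular, on each dyadic annulus $\psi^2$ is comparable to a constant multiple of $\Phi^2$.

Let $r$ be large and $\eta=C(\log r)^{-\mu}$, with $C$ such that $(1-\eta)F_-\le(1+\eta)F_+$ for $\rho\ge r$. Between this subsolution and this supersolution lies a solution $v$ of $H_Tv=0$ on $\{\rho>r\}$. The quotient $g=v/\psi$ is bounded uniformly in $r$ and solves $\dv(\psi^2\nabla g)=0$. By Lemma~\ref{lem:comp}, its supremum and infimum over $\{\rho\ge r'\}$ are attained on $\{\rho=r'\}$, for each $r'>r$. Harnack's inequality, applied to $\sup g-g$ and $g-\inf g$ on the sphere $\rho=2r'$, gives
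\[
\osc_{\rho\ge2r'}g\le\kappa\osc_{\rho\ge r'}g
\]
with a fixed $\kappa<1$. So the oscillation of $g$ on $\{\rho\ge r^2\}$ is bounded by a negative power of $r$. Since $F/\psi=g(1+O(\eta))$, the oscillation of $F/\psi$ there is $O((\log r)^{-\mu})$. Thus $F/\psi$ has a positive limit, which we normalize to be $1$. This proves the bound on $\mathfrak r$ and the two-sided bound on $\psi$.

Next, $\Delta\mathfrak r+2\nabla\log F\cdot\nabla\mathfrak r=(1+\mathfrak r)H_TF/F$. On a ball centered at $z$ whose radius is a small multiple of $d$, the drift is $O(d^{-1})$ and the right side is $O(\sigma^{-\mu}d^{-2})$. The interior gradient estimate gives $d|\nabla\mathfrak r|\les\sigma^{-\mu}$.

If $k=0$, then $\rho^4\psi^2=1+O(\sigma^{-2}+\sum_a\la z^a\ra^{-\delta})$. If $k\ge1$, then $\psi^2\les\rho^{-4}\sigma^{-2}$. These bounds give \eqref{mass}.
\end{proof}

\begin{rmk}\label{rmk:unif}
The proofs show that $r_0,\Lambda,L$ and the constants in the two-sided bound for $\psi$ depend only on the following data: the constants in \eqref{decay} and Lemma~\ref{lem:two}, upper and positive lower bounds for $\phi_a$ and a bound for $\nabla\phi_a$ on compact sets, and the constant in $|z^a|+|z^b|\gtrsim|z|$. For $k\ge1$, these data therefore give an upper bound for $n_T$.
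\end{rmk}

We end the section with a Hardy inequality.

\begin{lemma}\label{lem:hardy}
Let $H_T$ be critical, and let $g_0$ be the mean of $g\in C^1$ over $\{\rho<2\}$ with respect to $\psi^2dz$. For $r\ge2$,
\[
\int_{\rho<r}\psi^2\la z\ra^{-2}(g-g_0)^2\,dz\les\int_{\rho<4r}\psi^2|\nabla g|^2\,dz .
\]
\end{lemma}

\begin{proof}
Let $S_0=\{\rho<2\}$ and $S_j=\{2^{j-1}<\rho<2^{j+1}\}$ for $j\ge1$ and $2^j\le r$. Both $S_j$ and $S_j\cap S_{j+1}$ have $\psi^2dz$-measure comparable to $\nu_j=(1+j)^{-2k}$. Let $g_j$ be the mean over $S_j$, and let $D_j$ be the integral of $\psi^2|\nabla g|^2$ over a slight enlargement of $S_j$. The Poincar\'e inequality on a chain of balls gives $\int_{S_j}\psi^2(g-g_j)^2\les4^jD_j$. Hence $\nu_j(g_{j+1}-g_j)^2\les4^j(D_j+D_{j+1})$. As $\nu_j$ is nonincreasing,
\[
2^{-j}\nu_j^{1/2}|g_j-g_0|\les\sum_{i\le j}2^{i-j}D_i^{1/2}.
\]
Square, sum in $j$, and use Young's inequality.
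\end{proof}

\section{Reduction to One Dimension}\label{sec:red}

Put $n_T(s)=s$ if $k_T=0$ and $n_T(s)=n_T$ otherwise. For a vector $A=(A_T)$ let
\[
\cR_\nu(A)=s^{-\nu}\sum_{k_T=0}A_T^2+s^{-1/3}\sum_{k_T\ge1}A_T^2 .
\]
Given $\alpha\in H^1_0((s_0,S);\R^{\cC})$, set $A_T=s^{-k_T}\alpha_T$ for $T\in\cC$ and $A_T=0$ otherwise. With $\nu_+=1$ and $\nu_-=\frac43$, define
\[
\mathfrak q_\pm(\alpha)=\int_{s_0}^S\Big[(1\pm C_0s^{-1/4})\sum_{T\in\cC}n_T(s)|\alpha_T'|^2-2\la GA,A\ra\pm C_0\cR_{\nu_\pm}(A)\Big]ds .
\]
Let $N_\pm(S)$ be the index of $\mathfrak q_\pm$, that is, the largest dimension of a subspace on which it is negative definite.

\begin{prop}\label{prop:red}
There are $C_0$, $s_0>(2C_0)^4$ and $C$ such that, for small $E>0$ and $S=\frac12|\log E|$,
\[
N_+(S-10\log S)\le N(E)\le N_-(S)+C .
\]
\end{prop}

We first write the quadratic form $Q$ of $H$ as an integral over spheres. We then analyze the form on each sphere, and finally integrate in the radius. In this section $s$ is always large, and implicit constants do not depend on it.

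\subsection{A ground state representation}

If $H_T$ is subcritical, choose $\kappa_T>0$ so that $H_T-\kappa_T\one_{\{|z|<2\}}$ is critical. If $H_T$ is critical, let $\kappa_T=0$. From now on $\psi_T$ and $n_T$ refer to these critical operators, so they are defined for all four triples. Let $\widetilde V_T=V_T-\kappa_T\one_{\{|z|<2\}}$, and let $\widetilde V$ be the total potential in \eqref{H} with $\widetilde V_T$ in place of $V_T$.

Write $x=R\omega$ with $R=e^s$ and $\omega$ in the unit sphere $\Sp$ of $X$. Let $\theta_C=|\omega^C|$ and $\vartheta=\min_T\theta_T$. We need three geometric facts.

First, $X_T\cap X_C=\{0\}$ if $C\not\subset T$. So we may fix a small $\theta_0$ such that the caps $\{\theta_T<8\theta_0\}$ are disjoint, and $\theta_C\gtrsim1$ on the cap of $T$ for all $C\not\subset T$.

Second, if the pairs $a\neq b$ are disjoint then $X^a\perp X^b$. Otherwise they lie in a triple $T$, and $\theta_a+\theta_b\approx\theta_T$.

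Third, $\theta_{T'}^{-2}=G_{TT'}$ on the circle $\{\theta_T=0\}$. Indeed, if $T$ omits $i$, then $X_T=v_i\otimes\R^2$, where $v_i\in\R^4$ has the entries $\delta_{il}-m_i/M$. The squared cosine of the angle between $v_i$ and $v_j$ in the mass metric is $m_im_j/((M-m_i)(M-m_j))$, and this equals $1-1/G_{TT'}$.

Define
\[
p=1+\sum_T\chi\Big(\frac{\theta_T}{4\theta_0}\Big)(\theta_T^{-2}-1),\qquad P=\frac{(-\Delta_\Sp+4)p}{p},\qquad f_A=\frac1p\sum_TA_T\theta_T^{-2}\quad(A\in\R^4).
\]
Then $p\approx\vartheta^{-2}$. Since $|x^T|^{-2}=R^{-2}\theta_T^{-2}$ is harmonic off $X_T$, we have $(-\Delta_\Sp+4)\theta_T^{-2}=0$ for $\theta_T>0$. So $P$ is smooth and vanishes for $\vartheta<4\theta_0$, and
\begin{equation}\label{fAeq}
-\dv(p^2\nabla f_A)+p^2Pf_A=0\qquad\text{for }\vartheta>0 .
\end{equation}
The function $f_A$ is smooth on $\Sp$. For $\theta_T<4\theta_0$,
\begin{equation}\label{fA}
f_A=A_T+\theta_T^2\sum_{T'\ne T}A_{T'}\theta_{T'}^{-2}=A_T+\theta_T^2(GA)_T+O(\theta_T^3|A|),
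\end{equation}
and this expansion may be differentiated. In particular $|\nabla f_A|+|Pf_A|\les\vartheta|A|$.

We use the scales
\[
\eps=s^{-1/4},\qquad t=s^{-20},\qquad\lambda=s+\log t .
\]
Let $\Theta$ be smooth and concave, with $\Theta(y)=y$ for $y\le-1$ and $\Theta(y)=0$ for $y\ge1$. Put
\[
j_a=\begin{cases}\phi_a(x^a),&a\text{ resonant},\\ 1+\lambda^{-1}\Theta(\phi_a(x^a)-\lambda),&a\text{ regular},\end{cases}\qquad J=\prod_aj_a .
\]
For a regular pair, $j_a=1$ if $\theta_a\ge Ct$, and $j_a=\phi_a/\lambda$ if $\phi_a\le\lambda-1$. On the transition set $|\phi_a-\lambda|\le1$ we have $\theta_a\approx t$ and $j_a=1+O(1/s)$. It follows that
\begin{equation}\label{J}
s^{-6}\les J\les1,\qquad|J-1|\les\sum_a(t/\theta_a)^{1/2},\qquad J\approx1\ \text{ off }\ \mathcal Z=\{\min_a\theta_a<R^{-1/2}\}.
\end{equation}
The set $\mathcal Z\subset\Sp$ has measure $O(R^{-1})$. It is therefore negligible in any integral whose integrand is bounded by a power of $s$.

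We glue $U_0=R^{-2}pJ$ to the three-body ground states by setting
\[
\xi_T=\log\frac{s^{k_T}\psi_T(x^T)}{U_0},\qquad\chi_T=\chi(\theta_T/\eps),\qquad U=U_0\exp\Big(\sum_T\chi_T\xi_T\Big).
\]
Thus $U=s^{k_T}\psi_T$ for $\theta_T\le\eps$, and $U=U_0$ for $\vartheta\ge2\eps$. Let $d_T=\min_{a\subset T}\la x^a\ra$. Let $e_T=s^{-2}$ if $k_T=0$ and $e_T=s^{-1}\log s$ otherwise. We claim that
\begin{equation}\label{xi}
|\xi_T|+d_T|\nabla\xi_T|\les e_T\qquad\text{for }t\le\theta_T\le4\theta_0 .
\end{equation}
Indeed, with $\sigma=\log|x^T|=s+O(\log s)$, \eqref{psi} gives
\[
e^{\xi_T}=(1+\mathfrak r)\Big(\frac s\sigma\Big)^{2k_T}\prod_{a\subset T\text{ regular}}\frac{\phi_a}{sj_a}\ \prod_{a\not\subset T}j_a^{-1}.
\]
For a regular pair, $\phi_a/j_a=s+O(\log s)$, and the gradient of $\log(\phi_a/j_a)$ is $O(s^{-1}\la x^a\ra^{-1})$. The last product is $1+O(R^{-\delta})$, with gradient $O(R^{-1-\delta})$. This proves \eqref{xi}.

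For the weight $w=R^4U^2$ we conclude that
\begin{equation}\label{w}
w=p^2J^2\Big(1+O\big(\tfrac{\log s}s\big)\one_{\{\vartheta\le2\eps\}}\Big)\ \text{ for }\vartheta\ge t,\qquad w\approx R^4s^{2k_T}\psi_T^2\ \text{ for }\theta_T\le4\theta_0 .
\end{equation}

For a vector field $Z$ let $\cP(Z)=\widetilde V-\dv Z-|Z|^2$. Integration by parts gives
\begin{equation}\label{ric}
\int|\nabla u|^2+\widetilde Vu^2=\int|\nabla u-Zu|^2+\cP(Z)u^2 .
\end{equation}
We take $Z=\nabla\log U-\sum_Tk_T\chi_T\nabla\log s$ and $\cW=R^2\cP(Z)-P$. If $u=Uf$ is supported in the region of large $s$, then \eqref{ric} becomes $Q(u)=\int Q_s(f)\,ds$, where
\begin{equation}\label{Qs}
Q_s(f)=K_s(f)+q_s(f)+\int_\Sp w\cW f^2+\sum_T\kappa_TR^2\int_{\Sp\cap\{R\theta_T<2\}}wf^2,
\end{equation}
\[
K_s(f)=\int_\Sp w\Big|\partial_sf+\frac1s\sum_Tk_T\chi_Tf\Big|^2,\qquad q_s(f)=\int_\Sp w\big(|\nabla_\Sp f|^2+Pf^2\big).
\]
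Also $\|u\|_2^2=\int R^2\int_\Sp wf^2\,d\omega\,ds$.

The next lemma shows that $\cW$ is an error term. Its lower bound is better than its upper bound, and case (iv) of Theorem~\ref{thm:main} depends on this. Write $\one_T$ for the indicator function of $\{\eps\le\theta_T\le2\eps\}$.

\begin{lemma}\label{lem:W}
We have $-\cW_-\les\cW\les\cW_-+\cW_+$, where
\begin{align*}
\cW_-&=R^{-\delta}+s^{-9}\one_{\{\vartheta\ge\eps\}}\sum_a\theta_a^{-3/2}+\sum_Te_T\eps^{-2}\one_T\sum_{a\subset T}(\eps/\theta_a)^{3/2},\\
\cW_+&=s^{-1}t^{-2}\sum_{a\text{ regular}}\one_{\{\vartheta\ge\eps,\ \theta_a\le Ct\}}+\sum_Te_T^2\one_TR^2d_T^{-2}.
\end{align*}
For $A\in\R^4$,
\begin{equation}\label{WfA}
\int_\Sp w\cW_-f_A^2\les\cR_{4/3}(A),\qquad\int_\Sp w\cW_+f_A^2\les\cR_1(A).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_T=\nabla\log\psi_T$ and $Z_0=\nabla\log U_0$. For $\theta_T\le2\eps$ we have $P=0$. There $\cP(Z_T)$ is the sum of the potentials of the clusters not contained in $T$, which is $O(R^{-2-\delta})$. For $\vartheta\ge\eps$,
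\begin{multline*}
\cP(Z_0)=R^{-2}P+\sum_T\widetilde V_T+\sum_a\frac{(-\Delta+V_a)j_a}{j_a}\\
-\sum_{a\ne b}\nabla\log j_a\cdot\nabla\log j_b-2\nabla\log(R^{-2}p)\cdot\nabla\log J .
\end{multline*}
Here $\widetilde V_T=O(R^{-2-\delta})$. We can write $\nabla\log j_a=B_a'+B_a''$, where
\[
B_a'\in X^a,\qquad|B_a'|\les R^{-1}t^{1/2}\theta_a^{-3/2},\qquad|B_a''|\les R^{-1}\one_{\{\theta_a\le Ct\}},
\]
and $B_a''$ comes from differentiating $\lambda$. For disjoint pairs $B_a'\cdot B_b'=0$. Of two overlapping pairs, one satisfies $\theta_b\gtrsim\eps$, and then $|\nabla\log j_b|\les R^{-1}$. Also $|\nabla\log(R^{-2}p)|\les(\eps R)^{-1}$. So the second line is $O(R^{-2}s^{-9}\sum_a\theta_a^{-3/2})$.

For a resonant pair $(-\Delta+V_a)j_a=0$. For a regular pair, with $\Theta',\Theta''$ evaluated at $\phi_a-\lambda$,
\[
(-\Delta+V_a)j_a=-\frac{\Theta''}\lambda|\nabla\phi_a|^2+V_a\Big(j_a-\frac{\Theta'\phi_a}\lambda\Big)+O\big(j_aR^{-2}\theta_a^{-1}\one_{\{\theta_a\le Ct\}}\big).
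\]
The first term is nonnegative and $O(s^{-1}(tR)^{-2})$, and it is supported where $\theta_a\approx t$. The second vanishes unless $\theta_a\gtrsim t$, so it is $O(R^{-2-\delta})$. Both are supported where $j_a\approx1$. After division by $j_a$, the third is $O(R^{-2}s^{-9}\theta_a^{-3/2})$.

It remains to consider $\eps\le\theta_T\le2\eps$. Drop the index $T$ from $\chi_T$ and $\xi_T$, and let $D=Z_T-Z_0=\nabla\xi-k_T\nabla\log s$. Then $Z=Z_0+\chi D+\xi\nabla\chi$, and
\begin{multline*}
\cP(Z)=\chi\cP(Z_T)+(1-\chi)\cP(Z_0)+\chi(1-\chi)|D|^2\\
-\nabla\chi\cdot D-\dv(\xi\nabla\chi)-2\xi(Z_0+\chi D)\cdot\nabla\chi-\xi^2|\nabla\chi|^2 .
\end{multline*}
By \eqref{xi}, $|D|\les e_T/d_T$. Moreover $|Z_0|\les1/d_T$, $d_T\les\eps R$ and $|\nabla^l\chi|\les(\eps R)^{-l}$ for $l=1,2$. So the second line is $O(e_T(\eps Rd_T)^{-1})$, which is covered by $R^{-2}\cW_-$. The term with $|D|^2$ is nonnegative and is covered by $R^{-2}\cW_+$.

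We turn to \eqref{WfA}. By \eqref{mass} and \eqref{w}, $\int w\les s^6$, and $w\les\vartheta^{-4}$ for $\vartheta\ge\eps$. The support of $\one_T$ has measure $O(\eps^4)$. On it $f_A^2\les A_T^2+\eps^4|A|^2$, and $(\eps/\theta_a)^{3/2}$ has bounded mean. Hence
\[
\int w\cW_-f_A^2\les s^{-8}|A|^2+\sum_Te_T(\eps^{-2}A_T^2+\eps^2|A|^2)\les\cR_{4/3}(A).
\]
Since $\int\one_TR^2d_T^{-2}\les\eps^2s$, the second part of $\cW_+$ contributes at most a multiple of $\sum_Tse_T^2(\eps^{-2}A_T^2+\eps^2|A|^2)$. For the first part use $wf_A^2\les\sum_TA_T^2\theta_T^{-4}$. The integral of $\theta_T^{-4}$ over $\{\vartheta\ge\eps,\ \theta_a\le Ct\}$ is $O(t^2)$ if $a\not\subset T$. If $a\subset T$, it is $O(t^2\eps^{-2})$, and in that case $k_T\ge1$. All these contributions are $O(\cR_1(A))$.
\end{proof}

\subsection{Estimates on the sphere}

Fix $s$, let $f\in C^1(\Sp)$, and write $\nabla$ for $\nabla_\Sp$. On the cap of $T$ we use the coordinates $z=R\omega^T$ and $\varphi$, the polar angle of the component of $\omega$ in $X_T$. Then
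\[
d\omega=R^{-4}dz\,d\varphi,\qquad|\nabla f|^2\approx R^2|\nabla_zf|^2+|\partial_\varphi f|^2 .
\]
Let $\eta_T=\chi(\theta_T/t)$, $I_T=\int\eta_T\psi_T^2\,dz$ and $\mu_T=s^{2k_T}I_T$. By \eqref{mass},
\begin{equation}\label{I}
I_T=2\pi^2n_T(s)\big(1+O(s^{-1}\log s)\big),\qquad s\les\mu_T\les s^6 .
\end{equation}
Define
\[
\ell_T(f)=\frac{\int\eta_Twf}{\int\eta_Tw},\qquad\cE(f)=\int_\Sp w|\nabla f|^2,\qquad\cN(f)=\cE(f)+s^{10}|\ell(f)|^2,
\]
where $\ell(f)=(\ell_T(f))_T\in\R^4$. Let $c_T(\varphi)$ be the mean of $f(\cdot,\varphi)$ over $\{|z|<2\}$ with respect to $\psi_T^2dz$, and let $\bar c_T$ be the mean of $c_T$ over the circle.

\begin{lemma}\label{lem:sph}
We have
\begin{align}
&\int_{\theta_T\le2t}w(f-c_T)^2+\mu_T(\bar c_T-\ell_T(f))^2\les t^2\cE(f),\label{s1}\\
&\int_\Sp wf^2+\int_{\vartheta\ge\eps/2}w\vartheta^{-2}f^2\les\cN(f),\label{s2}\\
&\int_\Sp w\cW_-f^2\les s^{-1/2}\cN(f).\label{s3}
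\end{align}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:hardy}, applied for each $\varphi$, and \eqref{w} give
\begin{equation}\label{cap}
\int_{\theta_T<\theta_0}wR^2\la z\ra^{-2}(f-c_T)^2\les\cE(f).
\end{equation}
This bounds the first term in \eqref{s1}. Let $b_T(\varphi)=I_T^{-1}\int\eta_T\psi_T^2f\,dz$, whose mean over the circle is $\ell_T(f)$. By Cauchy--Schwarz, $\mu_T\|b_T-c_T\|_2^2\les t^2\cE(f)$, which completes the proof of \eqref{s1}. Similarly
\[
\mu_T\|b_T-\ell_T(f)\|_2^2\le\mu_T\|\partial_\varphi b_T\|_2^2\les\cE(f).
\]
Hence $\mu_T\|c_T\|_2^2\les\cN(f)$. The integral of $wc_T^2$ over $\{\theta_T<\theta_0\}$ is $O(\mu_T\|c_T\|_2^2)$. The integral of $w\theta_T^{-2}c_T^2$ over $\{\eps/2\le\theta_T<\theta_0\}$ is $O(\eps^{-2}\|c_T\|_2^2)$, and $\eps^{-2}\les\mu_T$. Together with \eqref{cap}, this bounds the part of \eqref{s2} where $\vartheta<\theta_0$.

By \eqref{J}, $J^{-30}$ has bounded mean on every ball in $\Sp$ of radius $\gtrsim\eps$. So H\"older's inequality gives, for such a ball with normalized measure, or for a fixed domain,
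\begin{equation}\label{holder}
\|g\|_{15/8}\les\|Jg\|_2 .
\end{equation}
On the connected domain $\{\vartheta>\theta_0/2\}$ this controls $\nabla f$ in $L^{15/8}$, and it controls $f$ on the part where $\vartheta<\theta_0$. The Poincar\'e inequality and the embedding $W^{1,15/8}\subset L^3$ in dimension five now give the rest of \eqref{s2}.

Let $B$ be a ball of radius $\eps/10$ centered in $\{\vartheta\ge\eps\}$. We claim that
\begin{equation}\label{local}
\int_B(\eps/\theta_a)^{3/2}f^2\les\int_BJ^2(\eps^2|\nabla f|^2+f^2).
\end{equation}
Rescale $B$ to unit size. Then $\theta_a/\eps$ becomes comparable to the distance $r$ from a submanifold of codimension two. Since $9/5<2$, Hardy's inequality in the two normal variables gives $\|f/r\|_{9/5}\les\|f\|_{W^{1,9/5}}$. Therefore
\[
\int r^{-3/2}f^2\le\|f/r\|_{9/5}^{3/2}\|f\|_3^{1/2}\les\|f\|_{W^{1,15/8}}^2,
\]
and \eqref{holder} proves \eqref{local}. On $B$ the function $p$ is comparable to a constant, and $\vartheta\ge\eps/2$. Sum \eqref{local} over a cover with bounded overlap and use \eqref{s2}. The three terms of $\cW_-$ contribute at most multiples of $R^{-\delta}\cN(f)$, $s^{-8}\cN(f)$ and $\max_Te_T\,\cN(f)$. This proves \eqref{s3}.
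\end{proof}

The next two lemmas say that $q_s$ is coercive where $\ell$ vanishes, and that the functions $f_A$ are almost $q_s$-orthogonal to this subspace.

\begin{lemma}\label{lem:coer}
There is $c>0$ such that $q_s(f)+s^{10}|\ell(f)|^2\ge c\,\cN(f)$ for large $s$.
\end{lemma}

\begin{proof}
The left side equals $\cN(f)+\int wPf^2$. If the claim fails, there are $s_n\to\infty$ and $f_n$ with $\cN(f_n)=1$ and $\limsup\int w_nPf_n^2\le-1$. By \eqref{s2} and \eqref{holder}, $f_n$ is bounded in $W^{1,15/8}_{\rm loc}(\{\vartheta>0\})$. Along a subsequence it converges to some $f$, weakly in this space and strongly in $L^{5/2}_{\rm loc}$. By \eqref{J} and \eqref{w}, $w_n\to p^2$ almost everywhere and locally boundedly on $\{\vartheta>0\}$. Lower semicontinuity and \eqref{s2} give
\[
\int p^2|\nabla f|^2\le1,\qquad\int p^2\vartheta^{-2}f^2<\infty,\qquad\int p^2Pf^2\le-1 .
\]
So $v=pf$ has $\nabla v\in L^2$ and $v/\vartheta\in L^2$. This allows us to cut off near the circles $\{\vartheta=0\}$ and integrate by parts, which yields
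\[
\int|\nabla v|^2+4v^2=\int p^2(|\nabla f|^2+Pf^2)\le0 .
\]
Thus $f=0$, contradicting $\int p^2Pf^2\le-1$.
\end{proof}

\begin{lemma}\label{lem:orth}
For $A\in\R^4$ we have $\cE(f_A)\les|A|^2$ and
\[
q_s(f_A)=-8\pi^3\la GA,A\ra+O(s^{-4/3}|A|^2),\qquad|q_s(f_A,f)|\les s^{-1}|A|\,\cN(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
Recall that $|\nabla f_A|+|Pf_A|\les\vartheta|A|$. We have $\int_{\vartheta\le2t}(w+p^2)\vartheta^2\les s^6t^2$. By \eqref{J} and \eqref{w},
\begin{equation}\label{wp}
\begin{aligned}
\int_{\vartheta\ge t}|w-p^2|\vartheta^2&\les t^{1/2}+\eps^2\frac{\log s}s\les s^{-4/3},\\
\int_{\vartheta\ge t}\frac{|w-p^2|^2}w\vartheta^2&\les t^{1/2}+\eps^2\frac{\log^2s}{s^2}\les s^{-2}.
\end{aligned}
\end{equation}
In particular $\int w\vartheta^2\les1$, so $\cE(f_A)\les|A|^2$. In $q_s(f_A)$ we may replace $w$ by $p^2$, with an error $O(s^{-4/3}|A|^2)$. The hypersurface $\{\theta_T=r\}$ has area $4\pi^3r^3(1+O(r^2))$. So \eqref{fAeq}, \eqref{fA} and Green's formula give
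\[
\int p^2(|\nabla f_A|^2+Pf_A^2)=-\lim_{r\to0}\sum_T4\pi^3r^3\cdot r^{-4}A_T\cdot2r(GA)_T=-8\pi^3\la GA,A\ra .
\]

For the last bound let $\eta=\sum_T\eta_T$. By Cauchy--Schwarz, \eqref{s2} and \eqref{wp}, up to an error $O(s^{-1}|A|\cN(f)^{1/2})$ the quantity $q_s(f_A,f)$ equals
\[
\int(1-\eta)p^2(\nabla f_A\cdot\nabla f+Pf_Af)=\sum_T\int f\,p^2\nabla f_A\cdot\nabla\eta_T .
\]
The density $p^2\nabla f_A\cdot\nabla\eta_T$ is $O(p^2|A|)$. It is supported in the shell $t\le\theta_T\le2t$, over which $p^2$ and $p^4/w$ have bounded integrals. It is also invariant under a simultaneous rotation of all four particles, and such a rotation translates $\varphi$. Write $f=(f-c_T)+(c_T-\bar c_T)+\bar c_T$. The middle term integrates to zero by the invariance. By \eqref{s1}, the other two contribute
\[
O\big(|A|(t\,\cE(f)^{1/2}+|\ell_T(f)|)\big)=O\big(s^{-5}|A|\cN(f)^{1/2}\big).\qedhere
\]
\end{proof}

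\subsection{The two bounds}

We now let $s$ vary. Given $u\in C_c^\infty(X)$, define for large $s$
\[
f=u/U,\qquad A_T(s)=\ell_T(f(s,\cdot)),\qquad\alpha_T=s^{k_T}A_T .
\]
Let $A^{\cC}$ be obtained from $A$ by setting the components outside $\cC$ equal to zero.

\begin{lemma}\label{lem:low}
For large $s$,
\[
\frac{Q_s(f)}{4\pi^3}\ge(1-Cs^{-1/4})\sum_{T\in\cC}n_T(s)|\alpha_T'|^2-2\la GA^{\cC},A^{\cC}\ra-C\cR_{4/3}(A^{\cC}).
\]
\end{lemma}

\begin{proof}
Write $f=f_A+f_0$. By \eqref{fA}, $|\ell(f_0)|\les t^2|A|$. We expand $q_s(f)$ and use Lemmas~\ref{lem:coer} and \ref{lem:orth}. We also use $\cW f^2\ge-C\cW_-(f_A^2+f_0^2)$ together with \eqref{WfA} and \eqref{s3}. The result is
\begin{equation}\label{ang}
q_s(f)+\int w\cW f^2\ge-8\pi^3\la GA,A\ra-C\cR_{4/3}(A)+\frac c2\cN(f_0).
\end{equation}
Since $\cE(f)\les|A|^2+\cN(f_0)$, any error of size $s^{-30}\cE(f)$ can be absorbed in \eqref{ang}.

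Next we bound $K_s$. On $\{\theta_T\le2t\}$ let $g=u/\psi_T=s^{k_T}f$. The contribution of this set to $K_s(f)$ is $K_T=\iint\psi_T^2|\partial_sg|^2\,dz\,d\varphi$, where $\partial_s$ is taken at fixed $\omega$. Let $\widetilde\partial_s$ be the derivative at fixed $(z,\varphi)$. The difference $\widetilde\partial_s-\partial_s$ is a tangent vector to $\Sp$ of length $\theta_T(1-\theta_T^2)^{-1/2}\les t$. Differentiating the identity $2\pi I_T\alpha_T=\iint\eta_T\psi_T^2g$ gives
\[
2\pi I_T\alpha_T'=\iint\eta_T\psi_T^2\,\widetilde\partial_sg+\iint(\widetilde\partial_s\eta_T)\psi_T^2(g-\alpha_T).
\]
The function $\widetilde\partial_s\eta_T$ is bounded, independent of $\varphi$, and supported in $\{\theta_T\le2t\}$. In the last integral we may therefore replace $g-\alpha_T$ by $s^{k_T}[(f-c_T)+(\bar c_T-A_T)]$. Cauchy--Schwarz and \eqref{s1} yield
\[
(2\pi I_T)^{1/2}|\alpha_T'|\le K_T^{1/2}+Ct\,\cE(f)^{1/2}.
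\]
By \eqref{I},
\[
K_s(f)\ge4\pi^3(1-Cs^{-1/4})\sum_{T\in\cC}n_T(s)|\alpha_T'|^2-Cs^{-30}\cE(f).
\]

Finally, let $T\notin\cC$. Its term in the last sum of \eqref{Qs} is at least a positive multiple of $R^2\bar c_T^2$. By \eqref{s1}, it is at least $s^9A_T^2-Cs^{-30}\cE(f)$ for large $s$. The quantity $s^9A_T^2$ absorbs all terms in \eqref{ang} that contain $A_T$, at the cost of $O(s^{-9}|A^{\cC}|^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
We choose $C_0$ large and then $s_0$ large. Recall that $N(E)$ is the index of $Q+E\|\cdot\|_2^2$ on $C_c^\infty(X)$, or equivalently on $H^1(X)$.

For the upper bound, multiply $Z$ by a radial cut-off that equals $1$ for $s\ge s_0$ and $0$ for $s\le s_0-1$. The resulting field and its divergence are bounded on $B_0=\{|x|<e^{s_0}\}$. By \eqref{ric}, for every $u\in C_c^\infty(X)$,
\[
Q(u)\ge\int_{B_0}\big(\tfrac12|\nabla u|^2-Cu^2\big)+\int_{s_0}^\infty Q_s(f)\,ds .
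\]
The first integral is nonnegative if $u$ is orthogonal to finitely many Neumann eigenfunctions of $B_0$. Impose these conditions, and also $\alpha(s_0)=\alpha(S)=0$. The number of conditions does not depend on $E$. For $s\ge S$ we have $ER^2\ge1$. By Cauchy--Schwarz and \eqref{I},
\[
ER^2\int_\Sp wf^2\ge2\pi\sum_T\mu_TA_T^2\gtrsim s|A|^2,
\]
and this dominates the negative terms in Lemma~\ref{lem:low}. Hence $Q(u)+E\|u\|_2^2\ge4\pi^3\mathfrak q_-(\alpha)$, with $\alpha$ restricted to $(s_0,S)$ and to the components in $\cC$. This gives $N(E)\le N_-(S)+C$.

For the lower bound, let $\alpha$ be smooth and compactly supported in $(s_0,S-10\log S)$, with values in $\R^{\cC}$. Define $A$ as at the start of the section, and take $f=f_{A(s)}$ and $u=Uf$. The map $\alpha\mapsto u$ is linear and injective. By Lemmas~\ref{lem:W} and \ref{lem:orth},
\[
q_s(f)+\int w\cW f^2\le-8\pi^3\la GA,A\ra+C\cR_1(A).
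\]
If $T\notin\cC$, then $f=O(R^{-2}|A|)$ for $R\theta_T<2$. So the last sum in \eqref{Qs} is $O(s^6R^{-2}|A|^2)$. On the support of $\alpha$ we also have $ER^2\int wf^2\les s^{-14}|A|^2$.

To estimate $K_s$, let $\beta=|A'|+|A|/s$. By \eqref{fA}, the expression inside the absolute value in $K_s$ is $s^{-k_T}\alpha_T'+O(\theta_T^2\beta)$ for $\theta_T\le\eps$, with $\alpha_T=0$ if $T\notin\cC$. It is $O(\beta)$ for $\vartheta\ge\eps$. We have $\int w\vartheta^4\les1$ and $\int_{\vartheta\ge\eps}w\les\log s$. Thus \eqref{mass} gives
\[
K_s(f)\le4\pi^3(1+Cs^{-1/4})\sum_{T\in\cC}n_T(s)|\alpha_T'|^2+Cs^{1/4}\beta^2 .
\]
Since $s^{-2k_T}\les n_T(s)/s$, we have $\beta^2\les s^{-1}\sum n_T(s)|\alpha_T'|^2+s^{-2}|A|^2$. Altogether, $Q(u)+E\|u\|_2^2\le4\pi^3\mathfrak q_+(\alpha)$. Hence $N(E)\ge N_+(S-10\log S)$.
\end{proof}

\section{Counting Eigenvalues}\label{sec:count}

It remains to find the indices of $\mathfrak q_\pm$. We use a standard consequence of Sturm's oscillation theorem.

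\begin{lemma}\label{lem:1d}
Let $\mu\in\R$ and $0<\gamma\le2$, and let $r_1,r_2$ be continuous with $r_1\ge-\frac34$. Let $\nu(S)$ be the index on $H_0^1(s_0,S)$ of
\[
\int_{s_0}^S(1+r_1)|y'|^2-(\mu+r_2)s^{-\gamma}y^2\,ds .
\]
If $\gamma<2$ and $r_1,r_2\to0$ at infinity, then
\[
\nu(S)=\frac{2\sqrt{\mu_+}+o(1)}{\pi(2-\gamma)}\,S^{1-\gamma/2}.
\]
If $\gamma=2$ and $r_1,r_2=O(s^{-1/4})$, then $\nu(S)=\frac1\pi(\mu-\frac14)_+^{1/2}\log S+O(1)$.
\end{lemma}

\begin{proof}
Increasing $s_0$ changes $\nu(S)$ by a bounded amount. For $\gamma<2$ it therefore suffices, by monotonicity, to treat $r_1=r_2=0$ and $\mu>0$. The solutions of $y''+\mu s^{-\gamma}y=0$ are $\sqrt s$ times Bessel functions of $\frac{2\sqrt\mu}{2-\gamma}s^{1-\gamma/2}$, and we count their zeros.

For $\gamma=2$ put $y=s^{1/2}v(\tau)$ with $\tau=\log s$. The form then lies between the two forms
\[
\int(1\pm Ce^{-\tau/4})\dot v^2-(\mu-\tfrac14\mp Ce^{-\tau/4})v^2\,d\tau .
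\]
If $\mu\le\frac14$, their indices are bounded by Bargmann's estimate, since $\int^\infty\tau e^{-\tau/4}d\tau<\infty$. If $\mu>\frac14$, the suitably scaled Pr\"ufer angle has derivative $(\mu-\frac14)^{1/2}+O(e^{-\tau/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In cases (i)--(iii) put $y_T=n_T(s)^{1/2}\alpha_T$. Then $A_T=\beta_Ty_T$, where $\beta_T=s^{-1/2}$ if $k_T=0$ and $\beta_T=n_T^{-1/2}s^{-k_T}$ otherwise. If $k_T\ge1$, then $n_T|\alpha_T'|^2=|y_T'|^2$. If $k_T=0$, then
\[
s|\alpha_T'|^2=\Big|y_T'-\frac{y_T}{2s}\Big|^2=|y_T'|^2+O\big(s^{-1/4}|y_T'|^2+s^{-7/4}y_T^2\big).
\]
The terms $\cR_{\nu_\pm}(A)$ are $O(s^{-2}|y|^2)$, and they are $O(s^{-7/3}|y|^2)$ if $\cC_0=\emptyset$. So the integrands of $\mathfrak q_\pm$ have the form
\[
(1+O(s^{-1/4}))|y'|^2-s^{-\gamma}\big(\la By,y\ra+O(s^{-1/4})|y|^2\big),
\]
where $s^{-\gamma}B$ is the leading part of the matrix $(2G_{TT'}\beta_T\beta_{T'})_{T,T'\in\cC}$. After diagonalizing the constant matrix $B$, we bound these forms from above and below by direct sums of scalar forms. We then apply Lemma~\ref{lem:1d} and Proposition~\ref{prop:red} with $S=\frac12|\log E|$. Replacing $S$ by $S-10\log S$ does not affect any of the formulas.

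In case (i), $\gamma=1$ and $B=2G^0\oplus0$. Each positive eigenvalue $g$ of $G^0$ contributes $\frac2\pi\sqrt{2gS}=\frac2\pi\sqrt{g|\log E|}$ to leading order. There is at least one such eigenvalue, because $G^0\ne0$ has trace zero.

In case (ii), $\gamma=\frac32$, since $G_{T_0T_0}=0$. The only nonzero entries of $B$ are $B_{T_0T}=B_{TT_0}=2G_{T_0T}n_T^{-1/2}$ for $T\in\cC_1$. Its only positive eigenvalue is $\mu=2(\sum_{T\in\cC_1}G_{T_0T}^2/n_T)^{1/2}$. So $N(E)\sim\frac4\pi\sqrt\mu\,S^{1/4}$, which is the stated formula.

In case (iii), $\gamma=2$ and $B=\cM\oplus0$, and the second part of Lemma~\ref{lem:1d} applies.

In case (iv) let $\cC_0=\{T_0\}$. Every other $T\in\cC$ has $k_T\ge2$, so
\[
|A_{T_0}A_T|\le s^{-2}|\alpha_{T_0}\alpha_T|\le s^{-3/2}\alpha_{T_0}^2+s^{-5/2}\alpha_T^2 .
\]
Thus $\mathfrak q_-$ is bounded from below by a positive multiple of
\[
\int s|\alpha_{T_0}'|^2-Cs^{-4/3}\alpha_{T_0}^2\,ds+\sum_{T\in\cC\setminus\{T_0\}}\int|\alpha_T'|^2-Cs^{-5/2}\alpha_T^2\,ds .
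\]
With $\tau=\log s$, the first integral becomes $\int\dot\alpha_{T_0}^2-Ce^{-\tau/3}\alpha_{T_0}^2\,d\tau$. By Bargmann's estimate each of these forms has index bounded in $S$.
\end{proof}

\begin{rmk}\label{rmk:n}
For $T\in\cC_1$, the number $n_T$ can be given any positive value by changing only $V_T$. Multiply $\psi_T$ by a smooth positive function that equals $1$ outside a ball. The product $\widetilde\psi$ is a positive solution for a potential that differs from $V_T$ by a bounded, compactly supported function. The new operator is nonnegative. It is critical because $\int\widetilde\psi^2|\nabla\chi(|z|/r)|^2dz\to0$ as $r\to\infty$. The function $\widetilde\psi$ still satisfies \eqref{psiasym}, and its norm is arbitrary. So whenever $\cC_0=\emptyset$ and $\cC_1$ has at least two elements, both alternatives in (iii) occur with the same masses and pair potentials.
\end{rmk}

\section{Pair Potentials Only}\label{sec:ex}

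In this section $V_T=0$ for all $T$, and we identify each $X^a$ isometrically with $\R^2$. Fix a radial $b\in C_c^\infty(\R^2)$ with $b(y)=1-|y|^2$ near the origin. For $g\ge0$ let
\[
W_g=e^{-gb}\Delta e^{gb}\in C_c^\infty(\R^2).
\]
A pair with potential $W_g$ is nonnegative and resonant, with $\phi_a=e^{gb}$. We first show that three such pairs can bind, and then that the binding can be removed by a repulsion in one pair.

\begin{lemma}\label{lem:bind}
There is $g>0$ with the following property. For every $m\ge1$, a triple with masses $1,1,m$ and all three pair potentials equal to $W_g$ satisfies $\inf\operatorname{spec}H_T<-1$.
\end{lemma}

\begin{proof}
Let $\Pi z=\sum_{a\subset T}z^a$. The two planes $X^a$ that involve the third particle meet at an angle with cosine $1/(m+1)$. The sum of their projections has the eigenvalues $1\pm\frac1{m+1}$, and the smaller one belongs to the remaining plane. So $\Pi$ has the eigenvalues $1+\frac1{m+1}$ and $2-\frac1{m+1}$. In particular $1\le\Pi\le2$, and $\Pi^2-\Pi\ge0$ has an eigenvalue that is at least $\frac34$.

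Fix a smooth $f$ that equals $1$ near the origin and is supported in a small ball. On this ball $B_a=-2gz^a$, and \eqref{conj} gives
\[
\la H_T\Phi f,\Phi f\ra=e^{6g}\int e^{-2g\la\Pi z,z\ra}\big(|\nabla f|^2-4g^2\la(\Pi^2-\Pi)z,z\ra f^2\big)\,dz .
\]
As $g\to\infty$, the integral of the first term is exponentially small, and that of the second is at most $-cg^{-1}$. Also $\|\Phi f\|_2^2\approx e^{6g}g^{-2}$. The Rayleigh quotient is thus at most $-c'g$, uniformly in $m$.
\end{proof}

\begin{lemma}\label{lem:tune}
Suppose that the pairs of $T$ are nonnegative. Let $\Lambda,L$ be as in Lemma~\ref{lem:bar}, let $\beta(y)=\chi(|y|/L)$, and fix $a\subset T$. Then $H_T+\Lambda\beta(z^a)\ge0$. If $H_T$ is not nonnegative, then $H_T+\tau\beta(z^a)$ is critical for some $\tau\in(0,\Lambda]$. For every $\tau>0$, a pair with potential $V_a+\tau\beta$ is regular.
\end{lemma}

\begin{proof}
The first claim holds because $\beta(z^a)\ge\one_{\{\rho<L\}}$. Let $\tau$ be the least number for which $H_T+\tau\beta\ge0$. If this operator dominated $\kappa\one_{\{\rho<L\}}$ with $\kappa>0$, then for small $\nu>0$
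\[
H_T+(1-\nu)\tau\beta=(1-\nu)(H_T+\tau\beta)+\nu H_T\ge\big((1-\nu)\kappa-\nu\Lambda\big)\one_{\{\rho<L\}}\ge0,
\]
contrary to the choice of $\tau$. Finally $H_a+\tau\beta\ge\tau\beta$ is subcritical, so the pair is regular by Lemma~\ref{lem:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Fix $g$ as in Lemma~\ref{lem:bind}.

(a) Let $V_{12}=V_{24}=W_g$ and $V_{14}=W_g+\tau\beta$. By Lemma~\ref{lem:tune} we can choose $\tau$ and $\beta$ so that the triple $124$ belongs to $\cC_1$.

Let $V_{13}=V_{23}=W_h$ with $0\le h\le g$. The operator $H_{123}$ is nonnegative for $h=0$ and is not for $h=g$. The set of $h$ for which it is nonnegative is closed, and we take its largest element. We claim that $H_{123}$ is then critical. By \eqref{conj} its form at $\Phi f$ is $\int\Phi^2(|\nabla f|^2+Wf^2)$. Here $\Phi\approx1$, the function $W$ is supported in a fixed ball $B$, and both depend continuously on $h$ in the uniform norm. If $H_{123}$ were subcritical, this form would dominate a positive multiple of $\int_Bf^2$, and hence one of $\int|\nabla f|^2+\int_Bf^2$. It would then remain nonnegative for slightly larger $h$. This proves the claim, and $123\in\cC_0$.

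By Lemma~\ref{lem:tune} we can choose a nonzero radial $V_{34}\ge0$ in $C_c^\infty$ so large that $H_{134}$ and $H_{234}$ are nonnegative. Every triple other than $123$ contains one of the regular pairs $14$ and $34$. So $\cC_0=\{123\}$ and $\cC_1\ne\emptyset$, and Theorem~\ref{thm:main}(ii) applies.

(b) Let $V_{13}=V_{23}=V_{14}=V_{24}=W_g$ and $V_{12}=W_g+\tau\beta$. The triples $123$ and $124$ have the same Hamiltonian. By Lemma~\ref{lem:tune} we can choose $\tau$ so that both belong to $\cC_1$. Choose $V_{34}$ as in (a). Every triple contains one of the regular pairs $12$ and $34$. Hence $\cC_0=\emptyset$, and all $\psi_T$ with $T\in\cC$ are square integrable.

It remains to show that $\cM$ has an eigenvalue above $\frac14$. The cosines of the angles between the three planes $X^a\subset X^{123}$ are at most $2^{-1/2}$ for all $m\ge1$. By Remark~\ref{rmk:unif}, we may take $\Lambda$ and $L$ independent of $m$. By Lemma~\ref{lem:bind}, $\tau\in[1,\Lambda]$. For $\tau$ in this interval, $\phi_{12}$ is the normalized radial solution of an ordinary differential equation. It depends continuously on $\tau$ and equals $\log|y|+c(\tau)$ outside a fixed ball. So Remark~\ref{rmk:unif} gives $n_{123}=n_{124}\le C$ with $C$ independent of $m$. By \eqref{G}, the largest eigenvalue of $\cM$ is at least
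\[
\frac{2G_{123,124}}{n_{123}}=\frac{(m+2)^2}{2(m+1)\,n_{123}},
\]
which tends to infinity with $m$. Theorem~\ref{thm:main}(iii) completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBV} S.~Barth, A.~Bitter and S.~Vugalter, \emph{The absence of the Efimov effect in systems of one- and two-dimensional particles}, J. Math. Phys. 62 (2021); arXiv:2010.08452.

\bibitem{Ef} V.~Efimov, \emph{Energy levels arising from resonant two-body forces in a three-body system}, Phys. Lett. B 33 (1970), 563--564.

\bibitem{EG} M.~B.~Erdo\u{g}an and W.~R.~Green, \emph{A weighted dispersive estimate for Schr\"odinger operators in dimension two}, Comm. Math. Phys. 319 (2013), 791--811.

\bibitem{FKS} E.~Fabes, C.~Kenig and R.~Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982), 77--116.

\bibitem{Gr} W.~R.~Green, \emph{Time decay estimates for the wave equation with potential in dimension two}, J. Differential Equations 257 (2014), 868--919.

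\bibitem{Grid1} D.~K.~Gridnev, \emph{Why there is no Efimov effect for four bosons and related results on the finiteness of the discrete spectrum}, J. Math. Phys. 54 (2013), 042105.

\bibitem{Grid2} D.~K.~Gridnev, \emph{Proof of the super Efimov effect}, arXiv:1405.1787.

\bibitem{Ja} R.~Jastrow, \emph{Many-body problem with strong forces}, Phys. Rev. 98 (1955), 1479--1484.

\bibitem{JN} A.~Jensen and G.~Nenciu, \emph{A unified approach to resolvent expansions at thresholds}, Rev. Math. Phys. 13 (2001), 717--754.

\bibitem{Kop} E.~Kopylova, \emph{Dispersive estimates for the 2D wave equation}, Russ. J. Math. Phys. 17 (2010), 226--239.

\bibitem{LYT} J.~Liang, H.~Yu and S.~Tan, \emph{Three-body scattering area of identical bosons in two dimensions}, arXiv:2601.20509.

\bibitem{Mur1} M.~Murata, \emph{Asymptotic expansions in time for solutions of Schr\"odinger-type equations}, J. Funct. Anal. 49 (1982), 10--56.

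\bibitem{Mur2} M.~Murata, \emph{Structure of positive solutions to $(-\Delta+V)u=0$ in $\R^n$}, Duke Math. J. 53 (1986), 869--943.

\bibitem{NFJG} E.~Nielsen, D.~V.~Fedorov, A.~S.~Jensen and E.~Garrido, \emph{The three-body problem with short-range interactions}, Phys. Rep. 347 (2001), 373--459.

\bibitem{Ni} Y.~Nishida, \emph{Semisuper Efimov effect of two-dimensional bosons at a three-body resonance}, Phys. Rev. Lett. 118 (2017), 230601; arXiv:1702.07532.

\bibitem{NMS} Y.~Nishida, S.~Moroz and D.~T.~Son, \emph{Super Efimov effect of resonantly interacting fermions in two dimensions}, Phys. Rev. Lett. 110 (2013), 235301.

\bibitem{OS} Yu.~N.~Ovchinnikov and I.~M.~Sigal, \emph{Number of bound states of three-body systems and Efimov's effect}, Ann. Physics 123 (1979), 274--295.

\bibitem{Pin} Y.~Pinchover, \emph{Topics in the theory of positive solutions of second-order elliptic and parabolic partial differential equations}, Proc. Sympos. Pure Math. 76, Part 1, Amer. Math. Soc., 2007, 329--355.

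\bibitem{RS} J.~Rau and M.~R.~Schulz, \emph{On the Efimov effect for four particles in dimension two}, arXiv:2602.05942.

\bibitem{Sob} A.~V.~Sobolev, \emph{The Efimov effect. Discrete spectrum asymptotics}, Comm. Math. Phys. 156 (1993), 101--126.

\bibitem{Univ} \emph{Universality of semisuper-Efimov effect}, preprint, arXiv:2002.07330.

\bibitem{VZ} S.~A.~Vugalter and G.~M.~Zhislin, \emph{The symmetry and Efimov's effect in systems of three quantum particles}, Comm. Math. Phys. 87 (1982), 89--103.

\bibitem{Ya} D.~R.~Yafaev, \emph{On the theory of the discrete spectrum of the three-particle Schr\"odinger operator}, Math. USSR-Sb. 23 (1974), 535--559.

\end{thebibliography}

\end{document}
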